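\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\renewcommand{\theclaim}{\Alph{claim}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1.}\quad}

\begin{document}

\title[A reverse Minami estimate]{A reverse Minami estimate for the
lattice Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that level repulsion in the Anderson model on $\Z^d$, $d\ge2$, is
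never of higher order than in the Gaussian orthogonal ensemble. For example,
let the random potential be uniformly distributed on an interval of any
length, and let $E$ lie in the interior of the deterministic spectrum. Then
the restriction to a large cube $\Lambda$ has at least two eigenvalues within
distance $\varepsilon\le1/|\Lambda|$ of $E$ with probability at least
$c(\varepsilon|\Lambda|)^3$, where $c>0$ depends neither on $\varepsilon$ nor
on $\Lambda$. Clusters of any fixed number of eigenvalues obey a bound of the
same form with another exponent. Neither localization nor delocalization is
assumed.
\end{abstract}

\maketitle

Two estimates control the eigenvalues of the Anderson model on the scale of
their mean spacing, whatever the energy and the strength of the disorder.
Consider a cube $\Lambda\subset\Z^d$ and an energy interval of length
$s/|\Lambda|$. By Wegner's estimate \cite{W}, the interval contains an
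eigenvalue with probability at most $Cs$. By Minami's estimate \cite{Min}, it
contains two with probability at most $Cs^2$; see \cite{BHS,CGK,GV} for more
than two. The first estimate has a converse. Completing an argument from
\cite{W}, Hislop and M\"uller \cite{HM} proved a positive lower bound for the
density of states, and this was carried over to continuum models in
\cite{DGHKM,G}. Their motivation was the study of local eigenvalue statistics.
The density of states, however, does not see the correlations between
eigenvalues, and it is these correlations that are expected to distinguish a
metal from an insulator.

This note supplies a converse to the second estimate: for $d\ge2$, two
eigenvalues are present with probability at least $cs^3$. The exponent $3$ is
that of the Gaussian orthogonal ensemble (GOE) \cite{Me}. It corresponds to a
level spacing density which vanishes linearly at the origin, as is expected in
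the metallic phase and also at the mobility edge \cite{SSSLS}. In the region of
localization the local statistics are Poissonian \cite{Min,GK}, and much more
is known. Outside this region, GOE statistics have been derived when the
disorder tends to zero as the volume grows, by Valk\'o and Vir\'ag \cite{VV}
for long thin boxes and recently by Yang and Yin \cite{YY} for tori in
$d\ge3$. The latter authors also announce a result for fixed weak Gaussian
disorder. We know of no earlier lower bound for two eigenvalues that holds at
arbitrary fixed disorder and survives the macroscopic limit. Ours applies, in
particular, to the interval of absolutely continuous spectrum obtained in the
preprint \cite{O}, and to any mobility edge in the interior of the spectrum of
the model studied there.

We write $(\cL\varphi)(x):=\sum_{|y-x|=1}\varphi(y)$ for the discrete Laplacian
on $\ell^2(\Z^d)$. For a cube $B\subset\Z^d$, let $B^\circ$ be the set of those
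sites of $B$ all of whose neighbours belong to $B$. A real symmetric matrix $A$,
indexed by a finite set that contains $B$, will be called \emph{free in $B$} if
\begin{equation}\label{free}
  A\delta_x=\cL\delta_x\qquad\text{for all }x\in B^\circ .
\end{equation}
The Anderson model in a cube $\Lambda$ is the random operator
\begin{equation}\label{H}
  H_\Lambda:=\cL_\Lambda+V
\end{equation}
on $\ell^2(\Lambda)$, where $\cL_\Lambda$ is any non-random matrix that is free
in $\Lambda$. This allows for Dirichlet, Neumann, periodic and all other real
boundary conditions. The potential $V$ multiplies by independent random
variables $V_x$ with a common Lebesgue density $\rho$. We assume that
\begin{equation}\label{rho}
  \rho_{\max}:=\esssup_{w\in\R}\rho(w)<\infty
  \qquad\text{and}\qquad
  \rho_{\min}:=\essinf_{w\in J}\rho(w)>0
\end{equation}
for some interval $J=[W_-,W_+]$ with $W_-<W_+$. For $0<\delta<2d$ we set
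\[
  I_\delta:=[-2d+W_-+\delta,\;2d+W_+-\delta].
\]
If $J$ is the support of $\rho$, these intervals exhaust the interior of the
deterministic spectrum. Finally, with $\chi$ denoting an indicator function, let
\[
  \cN_\Lambda(E,\varepsilon):=\tr\chi_{[E-\varepsilon,E+\varepsilon]}(H_\Lambda).
\]

\begin{theorem}\label{main}
Let $d\ge2$, assume \eqref{rho} and fix $\delta$. There are constants $c>0$ and
$L_0<\infty$, depending only on $d$, $\rho$, $J$ and $\delta$, such that
\begin{equation}\label{main-eq}
  \PP\bigl\{\cN_\Lambda(E,\varepsilon)\ge2\bigr\}
  \ge c\,\min\{1,\varepsilon|\Lambda|\}^{3}
\end{equation}
for every cube $\Lambda$ of side at least $L_0$, every $E\in I_\delta$ and every
$\varepsilon>0$.
\end{theorem}

\begin{theorem}\label{clusters}
Under the same hypotheses, for every integer $k\ge1$ there are $n<\infty$, $c>0$
and $L_0<\infty$, depending only on $k$, $d$, $\rho$, $J$ and $\delta$, such that
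\begin{equation}\label{clusters-eq}
  \PP\bigl\{\cN_\Lambda(E,\varepsilon)\ge k\bigr\}
  \ge c\,\min\{1,\varepsilon|\Lambda|\}^{n}
\end{equation}
for every cube $\Lambda$ of side at least $L_0$, every $E\in I_\delta$ and every
$\varepsilon>0$.
\end{theorem}

\begin{remark}
Together with Minami's estimate, Theorem~\ref{main} gives
\[
  cs^3\le\PP\bigl\{\cN_\Lambda(E,s/|\Lambda|)\ge2\bigr\}\le Cs^2,
  \qquad 0<s\le1 .
\]
The upper bound has the Poisson order and the lower bound has the GOE order. In
particular, the exponent in \eqref{main-eq} cannot be lowered for any model that
has GOE statistics at some energy in $I_\delta$.
\end{remark}

\begin{remark}
For $k=1$ the proof gives $n=1$, a finite-volume version of the bound in
\cite{HM}. For $k\ge3$ we do not obtain the GOE exponent $k(k+1)/2$: our $n$
is large and not explicit.
\end{remark}

\begin{remark}
The hypothesis $d\ge2$ cannot be dropped. If $d=1$ and the boundary conditions
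are of Dirichlet type, then the eigenvalues are simple for every potential. If
in addition $\rho$ has compact support, the left-hand side of \eqref{main-eq}
therefore vanishes for fixed $\Lambda$ and small $\varepsilon$.
\end{remark}

\noindent
Let $E_1\le E_2\le\dots$ be the eigenvalues of $H_\Lambda$. By Wegner's estimate,
the point processes $\mu_\Lambda:=\sum_i\delta_{|\Lambda|(E_i-E)}$ form a tight
family. The theorems have the following consequences for the level spacings and
for the limit points of this family.

\begin{corollary}\label{cor}
Let $d\ge2$ and assume \eqref{rho}.
\begin{enumerate}
\item[(i)] For every $\delta$ there is $c>0$ such that, for all large cubes and all
$0<s\le1$,
\[
  \frac1{|\Lambda|}\,\EE\,\#\bigl\{i:\ E_i\in I_\delta,\
  E_{i+1}-E_i\le s/|\Lambda|\bigr\}\ge cs^2 .
\]
\item[(ii)] Let $-2d+W_-<E<2d+W_+$, and let $\mu$ be a limit in distribution of
$\mu_\Lambda$ along a sequence of expanding cubes. Then there is $c>0$ such that
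$\PP\{\mu(I)\ge2\}\ge c|I|^3$ for every compact interval $I$ with $0<|I|\le1$.
Moreover, $\PP\{\mu(I)\ge k\}>0$ for every such $I$ and every $k$.
\end{enumerate}
\end{corollary}

\begin{remark}
Thus no limit point is a clock process, nor a mixture of clock processes. No
limit point has a two-point function that is $o(|x-y|)$ near the diagonal, as
are those of the unitary and symplectic ensembles.
\end{remark}

\begin{remark}
The power $\varepsilon^3$ is suggested by the codimension count of von Neumann
and Wigner \cite{NW2}, see also \cite{BW}: a real symmetric matrix must satisfy
three conditions in order to have $E$ as a double eigenvalue. This count says
nothing about the volume. Creating a degeneracy inside a bounded region and
summing over the positions of the region suggests only $|\Lambda|\varepsilon^3$,
which tends to zero on the scale of the level spacing. To obtain $|\Lambda|^3$ we
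show that a double eigenvalue can be created by adjusting the potential at three
sites that are \emph{arbitrarily far apart}. The adjustments have to stay inside
$J$, however short $J$ may be, and nothing is known about the propagation of waves
between the three sites.
\end{remark}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{clusters}]
Step~1 is a higher-order version of Wegner's argument \cite{W}. It reduces the
problem to counting the sets of sites by which a degeneracy can be created. In
Steps~2--4 we construct potentials on a cube of fixed size for which a prescribed
minor of $H_\Lambda-E$ can be made zero by a small change at one site. They are
built from an eigenvalue embedded in the continuous spectrum, a phenomenon that
goes back to \cite{NW1}. Steps~5 and~6 combine several such cubes. In Step~7 we sum
over their positions; the use of cubes of fixed size for this purpose is taken
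from \cite{HM}.

\step{1}
Fix $k$, $n$, $E$ and $\varepsilon\le1/|\Lambda|$. For integers $p\ge1$ put
\[
  R:=i\varepsilon(H_\Lambda-E+i\varepsilon)^{-1},\qquad
  Y_p:=\tr(R^*R)^p=\sum_ih(E_i)^p,
\]
where $h(\lambda):=\varepsilon^2/((\lambda-E)^2+\varepsilon^2)$. For an $n$-tuple
$X$ of distinct sites of $\Lambda$, let $\mathcal T_X$ be the event that $E$ can be
made an eigenvalue of $H_\Lambda$ of multiplicity at least $k$ by assigning suitable
values in $J$ to the $V_x$, $x\in X$, and leaving the other variables as they are.
Since $J$ is compact, this is a closed set of potentials.

\begin{claim}\label{A}
There is $C<\infty$, depending only on $k$, $n$, $J$ and $\rho_{\min}$, such that
\begin{equation}\label{flux}
  \sum_X\PP\bigl(\mathcal T_X\cap\{Y_1\le1\}\bigr)
  \le C\varepsilon^{-n}\,\PP\bigl\{\cN_\Lambda(E,\varepsilon)\ge k\bigr\}.
\end{equation}
\end{claim}

To prove this, fix $p$ with $2^p>4(n+2)$ and set $\Phi:=g_1(Y_1)g_2(Y_p)$. Here
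$g_1,g_2:\R\to[0,1]$ are smooth, $g_1$ equals $1$ up to $n+1$ and $0$ from $n+2$
on, and $g_2$ equals $0$ up to $k-\frac12$ and $1$ from $k$ on. Outside
$[E-\varepsilon,E+\varepsilon]$ we have $h<\frac12$. Thus, if
$\cN_\Lambda(E,\varepsilon)<k$ and $Y_1\le n+2$, then
$Y_p\le k-1+2^{1-p}(n+2)<k-\frac12$. Consequently $\Phi$ and all its derivatives
vanish unless
\begin{equation}\label{support}
  Y_1\le n+2\qquad\text{and}\qquad\cN_\Lambda(E,\varepsilon)\ge k .
\end{equation}

A rank-one perturbation changes the number of eigenvalues in an interval by at
most one. The superlevel sets of $h$ are intervals and $0\le h\le1$, so it also
changes $Y_1$ by at most one. On $\mathcal T_X\cap\{Y_1\le1\}$ the adjusted potential
therefore has $Y_1\le n+1$ and $Y_p\ge k$, that is, $\Phi=1$. We apply
$\sup_J|f|\le|J|^{-1}\int_J|f|+\int_J|f'|$ in each of the variables $V_x$, $x\in X$,
and use $\rho\ge\rho_{\min}$ on $J$. With $\partial_x:=\partial/\partial V_x$ this gives
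\begin{equation}\label{sobolev}
  \PP\bigl(\mathcal T_X\cap\{Y_1\le1\}\bigr)
  \le C\sum_{S\subset X}\EE\,\Bigl|\Bigl(\prod_{x\in S}\partial_x\Bigr)\Phi\Bigr| .
\end{equation}

Next, $\partial_xR=(i/\varepsilon)R\chi_{\{x\}}R$, and the adjoint identity holds
for $R^*$. Hence $\partial_{x_1}\cdots\partial_{x_l}Y_p$ is a sum of at most
$C(l,p)$ terms, each of which has, after a permutation of the sites, the modulus
\[
  \varepsilon^{-l}\,|A_1(x_1,x_2)|\,|A_2(x_2,x_3)|\cdots|A_l(x_l,x_1)| .
\]
Each $A_i$ is a non-empty product of factors $R$ and $R^*$, with at least two
factors if $l=1$. We have $\|R\|\le1$, and the Hilbert--Schmidt norm of $R$ is
$\|R\|_2=Y_1^{1/2}$. If $l\ge2$, the sum of the above product of moduli over
$x_1,\dots,x_l$ is at most $\prod_i\|A_i\|_2\le Y_1^{l/2}$, because taking moduli
of the entries of a matrix preserves its Hilbert--Schmidt norm. If $l=1$, it is at
most the trace norm of $A_1$, hence at most $Y_1$. The same applies to $Y_1$ in
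place of $Y_p$. By the chain rule and \eqref{support},
\[
  \sum_{x_1,\dots,x_l\in\Lambda}|\partial_{x_1}\cdots\partial_{x_l}\Phi|
  \le C\varepsilon^{-l}\,\chi_{\{\cN_\Lambda(E,\varepsilon)\ge k\}},
  \qquad 0\le l\le n .
\]
Now sum \eqref{sobolev} over $X$. The terms with $|S|=l$ acquire a factor at most
$|\Lambda|^{n-l}\le\varepsilon^{l-n}$ from the sites outside $S$, and \eqref{flux}
follows.

\step{2}
From here until Step~7 we fix $E_0\in\,]-2d+W_-,2d+W_+[$. For a matrix $A$ we write
$A(S,S')$ for its submatrix with rows $S$ and columns $S'$, and $A_S:=A(S,S)$.

\begin{claim}\label{B}
For every $r\ge1$ there are a potential $U$ on $\Z^d$ with values in a compact
subset of $]W_-,W_+[$ and an infinite set $Z_\infty\subset\Z^d$ with the following
property. If $\Pi$ is the orthogonal projection onto the kernel of $\cL+U-E_0$ in
$\ell^2(\Z^d)$, then $\Pi(S,S')$ is invertible for all $S,S'\subset Z_\infty$ with
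$|S|=|S'|=r$.
\end{claim}

Write $E_0=w_0+de$, where $w_0\in\,]W_-,W_+[$ and $e=2\cos\vartheta_0$ with
$\vartheta_0\in\,]0,\pi[$ and $q\vartheta_0\in\pi\Z$ for some integer $q\ge2$. Let
$\cL_1$ be the one-dimensional Laplacian and $v_0:=a\chi_{q\Z}$ with a small $a>0$.
We use elementary Floquet theory for $\cL_1+v_0$, see \cite[Chapter~7]{T}. At the
energy $2\cos\vartheta$ the transfer matrix over one period has the trace
\[
  2\cos q\vartheta-a\,\frac{\sin q\vartheta}{\sin\vartheta}.
\]
At $\vartheta_0$ this equals $\pm2$ and has a non-zero derivative. So there is a
non-empty open interval $\cG\subset\,]e-a,e+a[$ on which the trace is strictly
monotone and exceeds $2$ in modulus. In particular, $\cG$ lies in a spectral gap.

A solution $f\ne0$ of $(\cL_1+v_0)f=\lambda f$, $\lambda\in\R$, that is square
summable at $+\infty$ exists precisely when $\lambda$ is outside the spectrum. It
is unique up to a factor and satisfies
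\begin{equation}\label{floquet}
  f(m+2q)=\alpha(\lambda)f(m),\qquad0<\alpha(\lambda)<1 .
\end{equation}
The function $\alpha$ is injective on $\cG$. If $f(m)=0$, then also $f(m+q)=0$, so
$\lambda$ is an eigenvalue of the restriction of $\cL_1+v_0$ to
$\{m+1,\dots,m+q-1\}$. There are only finitely many such $\lambda$. After shrinking
$\cG$, we may therefore assume that $f$ has no zeros when $\lambda\in\cG$.

Call a potential $v$ on $\Z$ \emph{admissible} if $\|v\|_\infty<2a$ and $v-v_0$ has
finite support. Then $\cL_1+v$ has the same essential spectrum as $\cL_1+v_0$. Its
eigenvalues are simple and finite in number, and its eigenfunctions obey
\eqref{floquet} for large $m$. Given $\lambda_1,\dots,\lambda_r\in\cG$, there is an
admissible $v$ with eigenvalues as close to these numbers as we wish. Indeed, take
$r$ disjoint long segments, put $v=\lambda_i-e$ on the $i$th of them, and put $v=v_0$
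elsewhere. The restriction of $m\mapsto\exp(\mathrm{i}m\vartheta_0)$ to the $i$th
segment is then an approximate eigenvector for $\lambda_i$.

Fix an admissible $v$ with distinct eigenvalues $e_1,\dots,e_r\in\cG$ and real
normalized eigenfunctions $f_1,\dots,f_r$. The sequences
$\partial e_i/\partial v(m)=f_i(m)^2$ decay at different exponential rates, so they
are linearly independent. By the inverse function theorem, every $r$-tuple in some
neighbourhood of $(e_1,\dots,e_r)$ consists of eigenvalues of an admissible
potential. Let $e_*$ be the midpoint of $\cG$. Choose an admissible $v'$ with
eigenvalues $e_i'\in\cG$ so close to $2e_*-e_i$ that $(2e_*-e_i')_i$ has distinct
entries and lies in this neighbourhood. After changing $v$, we then have
$e_i+e_i'=2e_*$ for all $i$. Define
\[
  U(x):=v(x_1)+v'(x_2)+\dots+v'(x_d)+E_0-2e_*-(d-2)e_1' .
\]
Since $|U-w_0|\le3da$, the values of $U$ are as required when $a$ is small.

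Separation of variables gives $\Pi=\sum_\lambda P_\lambda\otimes P'_{E_0-\lambda}$.
Here $P_\lambda$ runs through the eigenprojections of $\cL_1+v$, and $P'_{E_0-\lambda}$
is the corresponding eigenprojection, possibly zero, of the remaining operator on
$\ell^2(\Z^{d-1})$. Take $m_0$ large, $y:=(m_0,\dots,m_0)\in\Z^{d-1}$, and let $Z_\infty$
consist of the sites $z_l:=(m_0+2ql,y)$, $l\ge0$. By \eqref{floquet},
\[
  \Pi(z_l,z_{l'})=\sum_\lambda c_\lambda\,\alpha(\lambda)^{l+l'},\qquad
  c_\lambda:=P_\lambda(m_0,m_0)P'_{E_0-\lambda}(y,y)\ge0 .
\]
Let $f_i'$ be an eigenfunction of $\cL_1+v'$ for $e_i'$. The product
$f_i\otimes f_i'\otimes(f_1')^{\otimes(d-2)}$ lies in the range of $\Pi$ and does not
vanish at $z_0$. Hence $c_{e_i}>0$, and at least $r$ different values of $\alpha$ occur
with positive weight. A generalized Vandermonde determinant $\det(\alpha_i^{l_j})$ is
positive if $0<\alpha_1<\dots<\alpha_r$ and $l_1<\dots<l_r$. The Cauchy--Binet formula
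now shows that all $r\times r$ minors of $(\Pi(z_l,z_{l'}))$ are positive. This proves
Claim~\ref{B}.

\step{3}
This step and the next one prove the following claim. Its point is that nothing is
assumed about $A$ outside the cube.

\begin{claim}\label{C}
Let $j\ge0$ be an integer and $0<\kappa<1$. There are a cube $B$, a set
$Z\subset B^\circ$, a number $b>0$ and, for each $E$ with $|E-E_0|\le b$, a
probability measure $\nu$ on $J^B$ whose Lebesgue density is bounded uniformly in
$E$, such that the following holds.

Let $A$ be a real symmetric matrix on a finite set $\Omega\supset B$ that is free in
$B$, and let $X,X'\subset\Omega\setminus B$ have $j$ elements each. For a potential $V$
on $B$, let $P$ be the determinant of $A+V-E$ with the rows $X$ and the columns $X'$
deleted. Choose $V$ according to $\nu$ and, independently, $z$ uniformly from $Z$. Then,
with probability at least $1-\kappa$, one can make $P$ zero by assigning to $V_z$ a
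suitable value in $J$.
\end{claim}

We call $(B,Z,\nu)$ a \emph{$(j,\kappa)$-resonator} and $z$ its \emph{control site}.
In the proof we may assume that $(A-E)_{\Omega\setminus B}$ is invertible. Indeed, such
$A$ are dense, and by compactness of $J$ the event in question is a closed condition on
$A$. So the bound on its probability passes to limits by Fatou's lemma.

Apply Claim~\ref{B} with $r:=j+1$ and fix a finite $Z\subset Z_\infty$ with
$|Z|\ge3\cdot4^r/\kappa$. Let $\gamma\in\,]0,1]$ be the smallest of the singular values
of the matrices $\Pi(S,S')$ with $S,S'\subset Z$ and $|S|=|S'|=r$. Let $3b$ be the
distance from the range of $U$ to $\R\setminus J$. We take for $\nu$ the law of
\begin{equation}\label{nu}
  V=U+(E-E_0)-\tau+w+\beta\eta\,t\quad\text{on }B,\qquad\beta:=\gamma/64 .
\end{equation}
Here $\tau\in[\eta,2\eta]$, $w\in[-\eta_0,\eta_0]^B$ and $t\in[-1,1]^Z$ are independent
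and uniformly distributed, and $t$ is extended by zero. The number $\eta\le b/4$ will be
chosen small, and $B$ and $\eta_0\le\eta$ will depend on it. The density of $\nu$ is at
most $(2\eta_0)^{-|B|}$, and the values of $V$ have distance at least $b$ from
$\R\setminus J$.

First let $t=0$ and replace $\tau$ by a complex variable, that is, consider
\[
  M(\zeta):=A-E+(U+E-E_0+w-\zeta)\chi_B .
\]
If $\operatorname{Im}\zeta>0$, then
$|\operatorname{Im}\langle u,M(\zeta)u\rangle|=\operatorname{Im}\zeta\,\|\chi_Bu\|^2$.
Together with our assumption on $A$, this shows that $G(\zeta):=M(\zeta)^{-1}$ exists and
that $\|G(\zeta)_B\|\le1/\operatorname{Im}\zeta$. Being rational, $G$ is also defined at
all but finitely many real points. For a unit vector $\xi\in\R^Z$ let
$u:=(\cL+U-E_0-\zeta)^{-1}\xi\in\ell^2(\Z^d)$ and $u^\circ:=\chi_{B^\circ}u$. By
\eqref{free},
\[
  M(\zeta)u^\circ-\xi=wu^\circ-(\cL+U-E_0-\zeta)(u-u^\circ),
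\]
and this vector is supported in $B$. Given $\eta$, we choose $B$ so large and $\eta_0$ so
small that $Z\subset B^\circ$ and that this vector has norm at most $\eta$, for all $\xi$,
all $w$ and all $\zeta\in i[\eta,2\eta]$. The choice does not depend on $A$ or $E$. For
these $\zeta$ we get $|\langle\xi,G(\zeta)\xi\rangle-\langle\xi,u\rangle|\le1$.

Now take any sequence $\eta\to0$, along which $A$, $E$ and $w$ may vary arbitrarily, and put
\[
  F_\eta(\zeta):=\eta\,\langle\xi,G(\eta\zeta)\xi\rangle,\qquad
  F(\zeta):=-\langle\xi,\Pi\xi\rangle/\zeta .
\]
The last estimate and the spectral theorem give $F_\eta\to F$ on $i[1,2]$. The functions
$(F_\eta-i)/(F_\eta+i)$ are holomorphic and bounded by $1$ in the upper half-plane. By
Vitali's theorem they converge there to $(F-i)/(F+i)$, which has modulus $1$ on the real
axis. Regarded as elements of the Hardy space $H^2$ of the disc, they thus converge
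weakly, with norms at most $1$, to a function of norm $1$. Hence they converge in norm.
It follows that $F_\eta\to F$ in measure on the real interval $[1,2]$.

Since the sequence was arbitrary, polarization yields the following. If $\eta$ is small
enough, then for all $A$, $E$ and $w$,
\begin{equation}\label{green}
  \bigl\|\eta\,G(\tau)_Z+(\eta/\tau)\,\Pi_Z\bigr\|\le\gamma/8
\end{equation}
with probability at least $1-\kappa/3$ with respect to $\tau$.

\step{4}
Fix $w$ and $\tau$ such that \eqref{green} holds, and put
$M_t:=M(\tau)+\beta\eta\,t=A+V-E$. We have $\|\eta G(\tau)_Z\|\le2$. Therefore
$G_t:=M_t^{-1}$ exists for all $t\in[-1,1]^Z$, and the resolvent identity gives
$\eta\|(G_t-G(\tau))_Z\|\le8\beta=\gamma/8$. As $\eta/\tau\ge\frac12$, we conclude that
\begin{equation}\label{singular}
  \text{all singular values of }\eta\,G_t(S,S')\text{ are at least }\gamma/4
\end{equation}
whenever $S,S'\subset Z$ and $|S|=|S'|=r$.

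The minor $P=P(t)$ is affine in each variable $t_z$. If it vanishes identically, there is
nothing to prove. Otherwise, write $\|\cdot\|$ for the maximum norm on $[-1,1]^Z$ and, in
this step, $\partial_z$ for $\partial/\partial t_z$. Fix $0<\sigma<1$ with
$r\sqrt{2\sigma}<\beta\gamma/4$, and call $z\in Z$ \emph{weak} if
$\|\partial_zP\|\le\sigma\|P\|$. We assert that there are fewer than $4^r$ weak sites.

Let $t^*$ be a point where $|P|$ is maximal, and let $K$ be the inverse of the matrix
obtained from $M_{t^*}$ by deleting the rows $X$ and the columns $X'$. For $\xi\in\R^Z$,
extend $K\xi$ by zero on $X'$. Then $M_{t^*}K\xi-\xi$ is supported in $X$, so
$K\xi-G_{t^*}\xi$ belongs to a fixed space of dimension $j$. Thus $K_Z-(G_{t^*})_Z$ has
rank at most $j<r$. By \eqref{singular}, the matrix $\widetilde K:=\beta\eta K_Z$ satisfies
\begin{equation}\label{blocks}
  \|\widetilde K(S,S')\|\ge\beta\gamma/4\qquad\text{for all $S,S'\subset Z$ with }|S|=|S'|=r .
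\end{equation}
On the other hand, $P(t^*+t)=P(t^*)\det(1+t\widetilde K)$, where $t$ is read as a diagonal
matrix. For $z\ne z'$ we therefore have, at the point $t^*$,
\[
  \frac{\partial_zP}{P}=\widetilde K(z,z),\qquad
  \frac{\partial_z\partial_{z'}P}{P}
  =\widetilde K(z,z)\widetilde K(z',z')-\widetilde K(z,z')\widetilde K(z',z).
\]
Since $\partial_zP$ is affine in $t_{z'}$, we also have
$\|\partial_z\partial_{z'}P\|\le\|\partial_zP\|$. So if $z$ and $z'$ are weak, then
$|\widetilde K(z,z')\widetilde K(z',z)|\le\sigma+\sigma^2\le2\sigma$. We can thus orient
each pair of weak sites in such a way that $z\to z'$ implies
$|\widetilde K(z,z')|\le\sqrt{2\sigma}$.

A tournament on $4^r$ vertices contains $2r$ vertices that can be ordered so that all
arrows point forward. (Pick a vertex, keep the larger of its sets of in- and
out-neighbours, and repeat.) If there were $4^r$ weak sites, we could take for $S$ the
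first $r$ and for $S'$ the last $r$ of these vertices. We would obtain
$\|\widetilde K(S,S')\|\le r\sqrt{2\sigma}$, contradicting \eqref{blocks}. This proves
the assertion. So the control site is weak with probability at most $\kappa/3$.

The polynomials on $[-1,1]^Z$ that are affine in each variable form a finite-dimensional
space, and the zero set of each non-zero one is a null set. By compactness of the unit
sphere, there is $c_0=c_0(|Z|,\kappa)>0$ such that every such polynomial $Q$ satisfies
$|Q(t)|\ge c_0\|Q\|$ with probability at least $1-\kappa/3$ with respect to $t$. If $z$ is
not weak, then with this probability
\[
  |\partial_zP(t)|\ge c_0\sigma\|P\|\ge c_0\sigma|P(t)| .
\]
In that case $P$ is made zero by changing $t_z$ by at most $1/(c_0\sigma)$, that is, by
changing $V_z$ by at most $\beta\eta/(c_0\sigma)$. None of $\beta$, $c_0$ and $\sigma$
depends on $\eta$. For small $\eta$ the change is at most $b$, and the new value lies in
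$J$. The three exceptional probabilities add up to $\kappa$, and Claim~\ref{C} is proved.

\step{5}
We now let several resonators act together.

\begin{claim}\label{D}
For every $k\ge1$ there are resonators $(B_i,Z_i,\nu_i)$, $i=1,\dots,n$, with $n=1$ if
$k=1$ and $n=3$ if $k=2$, such that the following holds for all $E$ in a neighbourhood of
$E_0$. Translate the resonators in any way that makes their cubes disjoint subsets of a
finite set $\Omega$, and let $A$ be a real symmetric matrix on $\Omega$ that is free in
each of these cubes. Choose the potentials and control sites of the resonators
independently. Then, with probability at least $2^{-k}$, one can assign values in $J$ to
the potential at the $n$ control sites so that $M:=A+V-E$ has a kernel of dimension at
least $k$.
\end{claim}

For $k=1$ a single $(0,\frac12)$-resonator will do. For $k\ge2$ we use the following
remark on general position. Given some resonators, let $O$ be the complement in $\Omega$
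of the interiors of their cubes. The entries of $A_O$ can be changed, subject to
symmetry, without affecting \eqref{free}. Suppose an event is a closed condition on $A$.
By Fatou's lemma, it suffices to bound its probability from below for Lebesgue-almost
every $A_O$. Since the $\nu_i$ have densities, we may then assume that a given minor of
$M$ is non-zero, provided it is a non-zero polynomial in $A_O$ and $V$.

This proviso holds for the following minors. Let $D$, $X$ and $X'$ be disjoint sets with
$|X|=|X'|$, consisting of control sites and of sites outside the cubes. Delete the rows
$D\cup X$ and the columns $D\cup X'$. Join each control site in $X\cup X'$ to the boundary
layer of its cube by a straight segment. Then use edges between sites of $O$ to obtain
disjoint paths from the sites of $X$ to those of $X'$. Set the off-diagonal entries of
$A_O$ equal to $1$ on these edges and to $0$ otherwise. The diagonal entries of $M$ are
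still independent variables. Consider the product of those that belong neither to $D$ nor
to a path. Its coefficient in the minor is, up to sign, a product of determinants of
tridiagonal matrices with off-diagonal entries $1$, each deprived of its first row and
last column. So the coefficient is $\pm1$.

Let $k=2$. Take three $(1,\frac14)$-resonators, with control sites $x$, $y$ and $z$. Let
$P_z$ be the minor of $M$ with row $x$ and column $y$ deleted, and define $P_x$ and $P_y$
by cyclic permutation. We apply Claim~\ref{C} to each resonator, conditionally on the
potentials and control sites of the other two. With probability at least $\frac14$, each
$P_u$, $u\in\{x,y,z\}$, can be made zero by a choice of $V_u\in J$. But $P_u$ does not
contain the potential at the other two control sites. Hence these three choices make all
three minors vanish at once.

Let $\Sigma$ be the Schur complement of $M$ on $\{x,y,z\}$. By general position, we may
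assume that it exists and that its off-diagonal entries are non-zero. Neither property
involves $V_x$, $V_y$ or $V_z$. The equations $P_x=P_y=P_z=0$ now read
\[
  \Sigma_{xx}=\frac{\Sigma_{xy}\Sigma_{xz}}{\Sigma_{yz}},\qquad
  \Sigma_{yy}=\frac{\Sigma_{xy}\Sigma_{yz}}{\Sigma_{xz}},\qquad
  \Sigma_{zz}=\frac{\Sigma_{xz}\Sigma_{yz}}{\Sigma_{xy}} .
\]
They say that $\Sigma$ has rank one. Thus $\dim\ker M=\dim\ker\Sigma=2$.

\step{6}
Let $k\ge3$, and suppose that Claim~\ref{D} holds for $k-1$. Let $T$ be the union of the
cubes of the resonators used for $k-1$, and $j:=|T|$. We add $j+1$ new
$(j,\frac1{2j+2})$-resonators, with control sites $x_0,\dots,x_j$. Let $\mathcal E$ be the
event that, for suitable values of $V_{x_0},\dots,V_{x_j}$ in $J$, there is a vector
$\psi\ne0$ with
\begin{equation}\label{dark}
  M\psi=0\qquad\text{and}\qquad\psi=0\ \text{ on }T .
\end{equation}
This is a closed condition on $A$, and it does not involve the potential in $T$.

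We show that $\mathcal E$ has probability at least $\frac12$. For this we fix the potential
in $T$ and use general position with respect to the new resonators only. Let
$\widehat M$ be $M$ with the columns $T$ deleted. We may assume that the minor of $M$
without the rows $\{x_0,\dots,x_j\}$ and the columns $T\cup\{x_0\}$ is non-zero. Then the
$|\Omega|-j-1$ rows of $\widehat M$ other than $x_0,\dots,x_j$ are linearly independent.
Let $P_i$ be the determinant of $\widehat M$ with the rows $x_l$, $l\ne i$, deleted. It
does not contain $V_{x_l}$ for $l\ne i$. By Claim~\ref{C}, with probability at least
$\frac12$ we can therefore make all the $P_i$ vanish at once. Then each row $x_i$ is a
linear combination of the independent rows. So $\widehat M$ has rank $|\Omega|-j-1$ but
$|\Omega|-j$ columns, which gives \eqref{dark}.

Now condition on an outcome in $\mathcal E$ for the new resonators, and fix values of
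$V_{x_0},\dots,V_{x_j}$ and a real vector $\psi$ satisfying \eqref{dark}. These equations
then hold for every potential in $T$. Choose a site $u$ with $\psi(u)\ne0$, so that
$u\notin T$. Replacing the basis vector $\delta_u$ by $\psi$ shows that $M$ is congruent
to $0\oplus M_{\Omega\setminus\{u\}}$. Hence
\[
  \dim\ker M=1+\dim\ker M_{\Omega\setminus\{u\}} .
\]
Deleting $u$ does not affect \eqref{free} in the old cubes. The induction hypothesis on
$\Omega\setminus\{u\}$ shows that, with conditional probability at least $2^{1-k}$, the
last dimension can be made at least $k-1$. This completes the proof of Claim~\ref{D}.

\step{7}
Fix $k$ and take the $n$ resonators of Claim~\ref{D}, with $E$ in the neighbourhood of
$E_0$ provided there. Let $\ell$ be the largest side of their cubes. If the side of
$\Lambda$ is at least $\ell$, then $\Lambda$ contains at least $|\Lambda|/(2\ell)^d$
disjoint cells of side $\ell$. Choose an ordered $n$-tuple of distinct cells and place the
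$i$th resonator in the $i$th cell. Let $\mathbb Q$ be obtained from $\PP$ by giving the
potential in the $i$th cube the law $\nu_i$. By \eqref{rho} and the boundedness of the
densities, $\mathbb Q\le C_1\PP$ with a constant $C_1$ that does not depend on $\Lambda$,
$E$ or the cells.

We condition on the potential outside the $n$ cubes, add it to $\cL_\Lambda$, and apply
Claim~\ref{D} to the resulting matrix $A$. We find that the average of
$\mathbb Q(\mathcal T_X)$ over all choices $X$ of the control sites is at least $2^{-k}$.
So there is a tuple $X$, with one site in each of the chosen cells, for which
\[
  \PP(\mathcal T_X)\ge 2^{-k}/C_1=:2c_1 .
\]
Wegner's estimate, $\EE\tr\chi_I(H_\Lambda)\le\rho_{\max}|\Lambda||I|$ for all intervals
$I$, holds for any non-random self-adjoint $\cL_\Lambda$ \cite{W,CGK}. It implies
\[
  \PP\{Y_1>1\}\le\EE\,Y_1\le\pi\rho_{\max}\,\varepsilon|\Lambda|\le c_1,
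\]
provided $\varepsilon|\Lambda|\le s_0:=\min\{1,c_1/(\pi\rho_{\max})\}$. In this range
$\PP(\mathcal T_X\cap\{Y_1\le1\})\ge c_1$.

Different tuples of cells give different tuples $X$, and for large $\Lambda$ there are at
least $c_2|\Lambda|^n$ of them, with $c_2>0$. Claim~\ref{A} now yields
\[
  \PP\bigl\{\cN_\Lambda(E,\varepsilon)\ge k\bigr\}
  \ge\frac{c_1c_2}{C}\,(\varepsilon|\Lambda|)^n
  \qquad\text{for }\varepsilon|\Lambda|\le s_0 .
\]
The left-hand side increases with $\varepsilon$. After decreasing the constant, we obtain
\eqref{clusters-eq} for all $\varepsilon>0$ and all $E$ near $E_0$. Finitely many such
neighbourhoods cover $I_\delta$. Taking the smallest $c$ and the largest $n$ and $L_0$
proves Theorem~\ref{clusters}. For $k=2$ we have $n=3$ in every neighbourhood, which
proves Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Let $\varepsilon:=s/(2|\Lambda|)$ and let $E$ range over the middle half of $I_\delta$.
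For large $\Lambda$, the interval $[E-\varepsilon,E+\varepsilon]$ lies in $I_\delta$. If it
contains two eigenvalues, it contains two consecutive ones. A given consecutive pair
arises in this way for a set of $E$ of measure at most $2\varepsilon$. Integrating
\eqref{main-eq} over $E$ and dividing by $2\varepsilon|\Lambda|=s$ gives the assertion.

(ii) For compact $I$, the set of point measures with $\mu(I)\ge k$ is vaguely closed. Hence
$\PP\{\mu(I)\ge k\}\ge\limsup\PP\{\mu_\Lambda(I)\ge k\}$ along the given sequence. It
remains to apply the theorems with $\varepsilon=|I|/(2|\Lambda|)$ at the energy
$E+a/|\Lambda|$, where $a$ is the midpoint of $I$.
\end{proof}

\begin{thebibliography}{DGHKM}
\frenchspacing

\bibitem[BHS]{BHS}
J. V. Bellissard, P. D. Hislop, and G. Stolz,
\emph{Correlation estimates in the Anderson model},
J. Stat. Phys. \textbf{129} (2007), 649--662.

\bibitem[BW]{BW}
M. V. Berry and M. Wilkinson,
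\emph{Diabolical points in the spectra of triangles},
Proc. Roy. Soc. London Ser. A \textbf{392} (1984), 15--43.

\bibitem[CGK]{CGK}
J.-M. Combes, F. Germinet, and A. Klein,
\emph{Generalized eigenvalue-counting estimates for the Anderson model},
J. Stat. Phys. \textbf{135} (2009), 201--216.

\bibitem[DGHKM]{DGHKM}
A. Dietlein, M. Gebert, P. D. Hislop, A. Klein, and P. M\"uller,
\emph{A bound on the averaged spectral shift function and a lower bound on the density
of states for random Schr\"odinger operators on $\R^d$},
e-print arXiv:1606.01579.

\bibitem[G]{G}
M. Gebert,
\emph{A lower Wegner estimate and bounds on the spectral shift function for continuum
random Schr\"odinger operators},
e-print arXiv:1807.10060.

\bibitem[GK]{GK}
F. Germinet and F. Klopp,
\emph{Spectral statistics for random Schr\"odinger operators in the localized regime},
J. Eur. Math. Soc. \textbf{16} (2014), 1967--2031.

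\bibitem[GV]{GV}
G. M. Graf and A. Vaghi,
\emph{A remark on the estimate of a determinant by Minami},
Lett. Math. Phys. \textbf{79} (2007), 17--22.

\bibitem[HM]{HM}
P. D. Hislop and P. M\"uller,
\emph{A lower bound for the density of states of the lattice Anderson model},
Proc. Amer. Math. Soc. \textbf{136} (2008), 2887--2893.

\bibitem[Me]{Me}
M. L. Mehta,
\emph{Random matrices}, 3rd ed., Elsevier, Amsterdam, 2004.

\bibitem[Min]{Min}
N. Minami,
\emph{Local fluctuation of the spectrum of a multidimensional Anderson tight binding model},
Commun. Math. Phys. \textbf{177} (1996), 709--725.

\bibitem[NW1]{NW1}
J. von Neumann and E. Wigner,
\emph{\"Uber merkw\"urdige diskrete Eigenwerte},
Phys. Z. \textbf{30} (1929), 465--467.

\bibitem[NW2]{NW2}
J. von Neumann and E. Wigner,
\emph{\"Uber das Verhalten von Eigenwerten bei adiabatischen Prozessen},
Phys. Z. \textbf{30} (1929), 467--470.

\bibitem[O]{O}
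OpenAI,
\emph{Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at
least three},
preprint, 2026, available at \texttt{github.com/openai/math}.

\bibitem[SSSLS]{SSSLS}
B. I. Shklovskii, B. Shapiro, B. R. Sears, P. Lambrianides, and H. B. Shore,
\emph{Statistics of spectra of disordered systems near the metal-insulator transition},
Phys. Rev. B \textbf{47} (1993), 11487--11490.

\bibitem[T]{T}
G. Teschl,
\emph{Jacobi operators and completely integrable nonlinear lattices},
Amer. Math. Soc., Providence, RI, 2000.

\bibitem[VV]{VV}
B. Valk\'o and B. Vir\'ag,
\emph{Random Schr\"odinger operators on long boxes, noise explosion and the GOE},
Trans. Amer. Math. Soc. \textbf{366} (2014), 3709--3728.

\bibitem[W]{W}
F. Wegner,
\emph{Bounds on the density of states in disordered systems},
Z. Phys. B \textbf{44} (1981), 9--15.

\bibitem[YY]{YY}
F. Yang and J. Yin,
\emph{Delocalization and bulk universality for finite-volume Anderson models at weak
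disorder},
e-print arXiv:2612.36895.

\end{thebibliography}
\end{document}
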